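\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fl}{\operatorname{Fl}}

\begin{document}

\begin{center}
\Large\bf Cohomological dimension of $\cD$-modules on flag varieties\\
in positive characteristic
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
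\end{center}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
En caract\'eristique $p>0$, un $\cD$-module sur une vari\'et\'e de drapeaux
peut avoir de la cohomologie sup\'erieure. Nous d\'eterminons le plus grand
degr\'e o\`u cela arrive, pour toute vari\'et\'e de drapeaux partiels de $SL_n$
et pour $p$ assez grand (th\'eor\`eme 1). Pour les drapeaux complets, ce degr\'e
vaut $\binom n2-\sqrt2\,n^{3/2}+O(n)$. La formule r\'esulte d'une minoration
valable pour tout $p$ (th\'eor\`eme 2) et d'une majoration par la fonction $a$
de Lusztig, valable pour $p$ grand (th\'eor\`eme 3).
\end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
In characteristic $p>0$, a $\cD$-module on a flag variety can have higher
cohomology. We determine the largest degree in which this happens, for every
partial flag variety of $SL_n$ and all sufficiently large $p$ (Theorem 1). For
complete flags this degree is $\binom n2-\sqrt2\,n^{3/2}+O(n)$. The formula
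follows from two estimates for an arbitrary simple group: a lower bound valid
for every $p$ (Theorem 2), and an upper bound in terms of Lusztig's
$a$-function, valid for large $p$ (Theorem 3).
\end{abstract}

\bigskip

Beilinson and Bernstein \cite{BB} proved that $\cD$-modules on a complex flag
variety have no higher cohomology. What remains of this theorem in
characteristic $p$ has been studied since Haastert \cite{Ha}, who proved it for
projective spaces and for $SL_3/B$. It also holds for odd-dimensional quadrics
when $p$ is large (Langer \cite{La}) and for $Sp_4/B$ when $p$ is odd (Samokhin
\cite{Sa}). Kashiwara and Lauritzen \cite{KL} found a nonzero $H^1$ on the
Grassmannian $Gr(2,5)$. R\k{a}czka \cite{Ra} recently showed that vanishing
fails on even-dimensional quadrics of dimension at least $4$ when $p$ is odd,
and he expects it to be rare for flag varieties of $SL_n$. These results do not
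say in how high a degree it can fail.

The passage from characteristic zero to characteristic $p$ through the Cousin
complex, in Section 3, is the method of \cite{KL}. The cohomological shift in
Lemma 2 is an instance of a phenomenon known for long intertwining functors
\cite{BFO,Lo}. The differences of $a$-values in Theorem 3 also occur in the
global dimensions of blocks of category $\cO$, computed by Coulembier and
Mazorchuk \cite{CM}. The functor used in Section 5 is a variant of the Frobenius
contraction studied by Gros and Kaneda \cite{GK}.

\section{Notation and preliminary results}

Let $G$ be a split, simple, simply connected group over $\Z$. Fix a maximal
torus $T$ and the Borel subgroup $B=TU$ of the positive roots. Let $(W,S)$ be
the Weyl group, $\ell$ its length function, $w_0$ its longest element, and
$\varpi_s$ the fundamental weights. We keep the same letters after base change
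to an algebraically closed field.

A subset $K\subset S$ defines a parabolic subgroup $P_K\supset B$, its Levi
subgroup $L_K$, and a subgroup $W_K$ of $W$ with longest element $w_K$. We put
$$\overline K=S\setminus K,\qquad X_K=G/P_K,\qquad n_K=\dim X_K,\qquad
\rho_K=\sum_{s\in K}\varpi_s,\qquad \rho=\rho_S .$$
Let $\Sigma_K$ be the set of positive roots which are not roots of $L_K$.

For a rational $P_K$-module $E$, let $\cL(E)$ be the equivariant sheaf on $X_K$
with fibre $E$. Thus $H^i(X_K,\cL(E))=R^i\Ind_{P_K}^GE$. The line bundle
$A=\cL(-\rho_{\overline K})$ is the smallest ample one, and the canonical bundle
is $\omega=\cL(\rho+w_K\rho)$. For $J\subset K$, the projection
$\pi:X_J\to X_K$ satisfies $R\pi_*\cO=\cO$. Our reference for rational modules
and their cohomology is \cite{J2}.

We write $\cD$ for Grothendieck's sheaf of differential operators. A
$\cD$-module is a left module which is quasi-coherent over $\cO$. The invariant
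we study is
$$\delta(X)=\max\{\,i : H^i(X,M)\neq0 \text{ for some $\cD$-module } M\,\}.$$
Pulling modules back along $\pi$ gives
\begin{equation}\label{mono}
\delta(X_J)\geq\delta(X_K)\qquad\text{for } J\subset K .
\end{equation}
In characteristic $p$, let $F$ be the Frobenius morphism, let $q=p^e$, and let
$G_e$ be the kernel of $F^e$ on $G$. The functor $F^{e*}$ is a self-equivalence
of the category of $\cD$-modules \cite{Ha}. We write $M=F^{e*}M_e$.

A $(\g,P_K)$-module is a rational $P_K$-module with a compatible action of
$\g=\operatorname{Lie}G$. An example is
$\Delta(E)=U(\g)\otimes_{U(\p_K)}E$, where $U(\g)$ is the ordinary enveloping
algebra in every characteristic. In characteristic zero, the finitely generated
$(\g,P_K)$-modules form the integral parabolic category $\mathsf O^K$, whose
objects have finite length.

Let $a$ be Lusztig's function on $W$ (see \cite{Lu}), and put
$$d_K=\ell(w_0)-a(w_0w_{\overline K}).$$

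\begin{prop}
In characteristic zero, let $N$ be a simple object of $\mathsf O^\emptyset$, and
let $K$ be the largest subset of $S$ such that $N\in\mathsf O^K$. Then
$\GK\, U(\g)/\Ann N\geq 2d_K$.
\end{prop}

\begin{proof}
Write the highest weight of $N$ as $w\eta-\rho$, with $\eta$ dominant and $w$ as
long as possible. Then $K=\{s: sw>w\}$. By the theorems of Joseph and Lusztig
(see \cite[Kap.~10]{J1} and \cite{BX}),
$$\GK\, U(\g)/\Ann N=2\GK N=2\big(\ell(w_0)-a(w_0w)\big).$$
A reduced word for $w$ begins with one for $w_{\overline K}$, so
$w\leq_{LR}w_{\overline K}$. Multiplication by $w_0$ reverses this preorder, and
$x\leq_{LR}y$ implies $a(x)\geq a(y)$. Hence
$a(w_0w)\leq a(w_0w_{\overline K})$.
\end{proof}

Finally, put $\varepsilon_K=\sum_{v\in W_K}(-1)^{\ell(v)}v$, and consider the
$W$-module
$$R_K=\C[W]\,\varepsilon_K\,e^{\rho_K}$$
inside the group algebra of the weight lattice. The stabilizer of $\rho_K$ is
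$W_{\overline K}$, so $R_K$ is a descent module of Solomon. By \cite{So}, its
character is
\begin{equation}\label{solomon}
\sum_{I\supset\overline K}(-1)^{|I\setminus\overline K|}\Ind_{W_I}^W1
\;=\;\sum_{I\supset K}(-1)^{|I\setminus K|}\Ind_{W_I}^W\operatorname{sgn}.
\end{equation}

\section{Cohomological dimension of flag varieties}

Let $m=(m_1,\ldots,m_k)$ be a composition of $n$. Let $\Fl(m)$ be the variety of
flags in $n$-space whose successive quotients have dimensions $m_1,\ldots,m_k$.
Form a graph on $\{1,\ldots,n\}$ by joining $i$ to $i+1$ whenever $i$ is one of
$m_1,\ m_1+m_2,\ \ldots,\ m_1+\cdots+m_{k-1}$. The sizes of its connected
components form a partition $\mu$ of $n$. Let $\nu$ be the conjugate partition,
and put
$$c(m)=\dim\Fl(m)-\dim\Fl(\nu)=\sum_j\binom{\nu_j}2-\sum_i\binom{m_i}2 .$$
We write $m'\preceq m$ if $m'$ is obtained from $m$ by merging adjacent parts,
allowing $m'=m$.

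\begin{theo}
In every characteristic $p>0$,
$$\delta(\Fl(m))\geq\max_{m'\preceq m}c(m').$$
There is an integer $p_0(n)$ such that equality holds for every composition $m$
of $n$ when $p\geq p_0(n)$.
\end{theo}

Here are some examples, with $p\geq p_0(n)$.

For the Grassmannian $\Fl(d,n-d)$ we have $\nu=(n-1,1)$, so
$\delta=(d-1)(n-d-1)$. For the incidence variety $\Fl(1,n-2,1)$ with $n\geq4$ we
have $\nu=(n-2,2)$, so $\delta=1$. The lower bounds in these two examples hold
for every $p$. By (\ref{mono}), the only flag varieties of $SL_n$ with
$\delta=0$ are therefore those found by Haastert.

For $\Fl(3,3,3)$ we have $\mu=(2,2,1^5)$ and $\nu=(7,2)$, so $c=21+1-9=13$. Its
two Grassmannian quotients give $10$. Thus $\delta=13$, whereas no Grassmannian
of $SL_9$ gives more than $12$.

Let $t(n,k)$ be the dimension of $\Fl(m)$ when $m$ has $k$ parts which differ by
at most one.

\begin{cor}
Let $\Fl_n$ be the variety of complete flags. For $p\geq p_0(n)$,
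$$\delta(\Fl_n)=\max_{1\leq k\leq n/2+1}\big(t(n,k)-(k-1)(n-k+1)\big)
=\binom n2-\sqrt2\,n^{3/2}+O(n).$$
\end{cor}

For $n=2,\ldots,10$ this gives $0,0,1,2,4,6,9,13,17$.

Theorem 1 comes from the next two estimates, in which $G$ is arbitrary.

\begin{theo}
Let $K,K'\subset S$ satisfy $\varepsilon_{K'}R_K\neq0$. Then
$\delta(X_K)\geq n_K-n_{K'}$ in every characteristic $p>0$.
\end{theo}

\begin{theo}
There is an integer $p_0$, depending only on the root system, such that for
$p\geq p_0$ and every $J\subset S$,
$$\delta(X_J)\leq b_J:=\max_{K\supset J}\,(n_K-d_K)
=\max_{K\supset J}\big(a(w_0w_{\overline K})-\ell(w_K)\big).$$
\end{theo}

The proof gives no value for $p_0$. We do not prove equality in Theorem 1 for
the remaining primes.

We prove Theorem 2 first, then Theorem 3, and then check that the two bounds
agree for $SL_n$.

\section{Proof of the lower bound}

In this section $X=X_K$ and $L=\omega\otimes A$.

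\begin{lem}
In characteristic $p$, the line bundle $L$ is a direct summand of $F^e_*\cO$ for
large $e$. Hence $H^i(X,L\otimes M)=0$ for every $\cD$-module $M$ and every
$i>\delta(X)$.
\end{lem}

\begin{proof}
We have $\omega^{1-q}=L^{-q}\otimes(\omega\otimes A^q)$, and both factors are
globally generated when $q$ is large. On a flag variety, the multiplication of
sections of two such bundles is surjective. Moreover $X$ is Frobenius split, so
the trace is a nonzero linear form on $H^0(X,\omega^{1-q})$. These facts are
proved in \cite[Chapters 1--3]{BK}.

We can thus choose $\sigma\in H^0(X,L^{-q})$ and
$\varphi\in H^0(X,\omega\otimes A^q)=\Hom(F^e_*L^{-q},\cO)$ whose product has
trace $1$. They make $\cO$ a direct summand of
$F^e_*L^{-q}=L^{-1}\otimes F^e_*\cO$. It follows that $L\otimes M$ is a direct
summand of $F^e_*\cO\otimes M=F^e_*F^{e*}M$, whose cohomology is that of the
$\cD$-module $F^{e*}M$.
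\end{proof}

\begin{lem}
Over $\C$, let $M$ be a $P_{K'}$-equivariant holonomic $\cD$-module on $X$. Then
$H^i(X,L\otimes M)=0$ for $i<n_K-n_{K'}$.
\end{lem}

\begin{proof}
Let $M'$ be the holonomic dual of $M$. It is again equivariant, and
$R\mathcal{H}om_\cD(M',\cD)=\omega\otimes M[-n_K]$. Therefore
$$H^i(X,L\otimes M)=\Ext_\cD^{\,n_K+i}(M',\cD\otimes_\cO A).$$
The functor $\Hom_\cD(\cD\otimes A,-)=\Gamma(X,A^{-1}\otimes-)$ is exact. This
follows from \cite{BB} after pulling back to $G/B$, because
$\rho-\rho_{\overline K}$ is dominant. So the coherent module $\cD\otimes A$ is
projective, and it is a direct summand of a finite sum of copies of $\cD$.

Put $D=\Gamma(X,\cD)$ and $N=\Gamma(X,M')$. By the equivalence of \cite{BB}, it
remains to prove
\begin{equation}\label{grade}
\Ext^j_D(N,D)=0\qquad\text{for } j<2n_K-n_{K'} .
\end{equation}

The moment map $T^*X\to\g^*$ is proper and generically finite, and $T^*X$ has
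trivial canonical bundle. By the Grauert--Riemenschneider theorem,
$\cO_{T^*X}$ has no higher cohomology. Hence $\gr D=\Gamma(T^*X,\cO)$, and this
ring has rational singularities. It is Cohen--Macaulay of dimension $2n_K$ and
finite over $\operatorname{Sym}\g$.

Choose a good filtration of $M'$. By equivariance, the moment map sends the
support of $\gr M'$ into $\p_{K'}^\perp$, which has dimension $n_{K'}$. As
$\gr N\subset\Gamma(T^*X,\gr M')$, the support of $\gr N$ has dimension at most
$n_{K'}$. Thus $\Ext^j_{\gr D}(\gr N,\gr D)=0$ for $j<2n_K-n_{K'}$. The graded
module of $\Ext^j_D(N,D)$ is a subquotient of this group, which proves
(\ref{grade}).
\end{proof}

We now prove Theorem 2. Let $Y\subset X$ be a Schubert variety. The groups
$H^*_Y(X,L)$ are computed by the Cousin complex \cite{Ke}. Its term of degree
$j$ is the sum of the groups $H^j_C(X,L)$, where $C$ runs over the $B$-orbits in
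$Y$ which have codimension $j$ in $X$.

Each $C$ is a coordinate subspace in a $T$-stable affine space, open in $X$ and
defined over $\Z$. So $H^j_C(X,L)$ has a basis of Laurent monomials, and each
weight occurs finitely often. Consequently each weight space of the Cousin
complex is obtained by base change from a finite complex of free $\Z$-modules of
finite rank.

The fibre of $L$ has weight $\lambda=\rho+w_K\rho-\rho_{\overline K}$. Counting
monomials gives the Euler characteristic as a sum over the fixed points:
$$\sum_j(-1)^j\operatorname{ch}H^j_Y(X,L)=
\sum_{yP_K\in Y^T}\frac{e^{y\lambda}}{\prod_{\beta\in\Sigma_K}(1-e^{y\beta})},$$
where each fraction is expanded as a series in the negative roots. The weight
$\lambda$ is $W_K$-invariant, and $\lambda-\rho=w_K\rho_K$. By Weyl's denominator
formula for $L_K$ and for $G$, the fixed points in the orbit $P_{K'}yP_K/P_K$
contribute
$$\pm\,\frac{\sum_{u\in W_{K'}yW_K}(-1)^{\ell(u)}e^{u\rho_K}}
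{\sum_{u\in W}(-1)^{\ell(u)}e^{u\rho}} .$$
The numerator is a nonzero multiple of
$\varepsilon_{K'}\,y\,\varepsilon_Ke^{\rho_K}$. By hypothesis it is nonzero for
some $y$. Choose a $P_{K'}$-orbit with nonzero contribution which is minimal for
the closure order. Let $Y$ be its closure and $r$ its codimension. Then
$H^j_Y(X_\C,L)\neq0$ for some $j$.

Over $\C$, the sheaves $\mathcal H^t_Y(\cO)$ are $P_{K'}$-equivariant holonomic
modules, and they vanish for $t<r$. Lemma 2 and the spectral sequence
$H^i(X,L\otimes\mathcal H^t_Y(\cO))\Rightarrow H^{i+t}_Y(X,L)$ give
$$j\geq r+n_K-n_{K'} .$$
By semicontinuity in one weight space, $H^j_Y(X,L)$ is also nonzero in
characteristic $p$. Schubert varieties are Cohen--Macaulay \cite[\S3.4]{BK}. In
characteristic $p$ this implies $\mathcal H^t_Y(\cO)=0$ for $t\neq r$, by a
theorem of Peskine and Szpiro \cite[III.4.1]{PS}. Hence
$$H^{j-r}\big(X,L\otimes\mathcal H^r_Y(\cO)\big)\neq0 .$$
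Lemma 1 gives $\delta(X)\geq j-r\geq n_K-n_{K'}$. \qed

\section{A vanishing theorem in characteristic zero}

In any characteristic, call a rational $P_J$-module $E$ \emph{admissible} if it
has finitely many weights and
$$R^i\Ind_{P_J}^{P_K}E=0\qquad\text{for all } i>0 \text{ and all } K\supset J .$$
Its weight spaces may have infinite dimension. In the rest of this section the
field has characteristic zero.

Let $E$ be a rational $P_K$-module and $N\in\mathsf O^K$. The action map
$U(\g)\otimes N\to N$ is $P_K$-linear for the adjoint action on $U(\g)$. By the
tensor identity, it makes $R^i\Ind_{P_K}^G(E\otimes N)$ a $U(\g)$-module. This
structure is $G$-equivariant and functorial in $E$ and $N$.

\begin{lem}
Suppose that $E$ has finite dimension and that
$H=R^i\Ind_{P_K}^G(E\otimes N)$ is nonzero. Then
$\GK\, U(\g)/\Ann H\leq2(n_K-i)$.
\end{lem}

\begin{proof}
Choose a $P_K$-stable good filtration of $N$. Then $E\otimes\gr N$ is a finitely
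generated equivariant module over $\operatorname{Sym}(\g/\p_K)$. It defines a
coherent sheaf $\mathcal N$ on $T^*X_K$. For the induced filtration of $H$, the
module $\gr H$ is a subquotient of $H^i(T^*X_K,\mathcal N)$.

The latter is a finitely generated $\operatorname{Sym}\g$-module, supported
where the fibres of the moment map have dimension at least $i$. The moment map
is semismall \cite{BM}, so this locus has dimension at most $2(n_K-i)$. Thus $H$
is finitely generated and $\GK H\leq2(n_K-i)$.

Let $H_0$ be a finite-dimensional $G$-stable subspace which generates $H$. The
left ideal of elements killing $H_0$ is $G$-stable, hence two-sided, hence equal
to $\Ann H$. Therefore $U(\g)/\Ann H$ embeds in a finite sum of copies of $H$.
\end{proof}

\begin{prop}
Let $E$ be an admissible $P_J$-module. Then $H^i(P_J,E\otimes N)=0$ for all
$N\in\mathsf O^J$ and all $i>b_J$.
\end{prop}

\begin{proof}
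Put $\Theta^i(N)=R^i\Ind_{P_J}^G(E\otimes N)$, so that
$H^i(P_J,E\otimes N)=\Theta^i(N)^G$. We may assume that these functors are not
all zero on $\mathsf O^J$. Let $i$ be the largest index with $\Theta^i\neq0$. We
have to show that $i\leq b_J$. The functor $\Theta^i$ is right exact, and
$\Theta^i(N)\neq0$ for some simple $N$.

We claim that
\begin{equation}\label{ann}
\Ann\Theta^i(N)\subset\Ann N .
\end{equation}
Otherwise there is a finite-dimensional $G$-submodule $V$ of $\Ann\Theta^i(N)$
with $VN\neq0$. The action map $V\otimes N\to N$ is then a nonzero morphism in
$\mathsf O^J$, so it is surjective. By right exactness the action map
$V\otimes\Theta^i(N)\to\Theta^i(N)$ is surjective. But it is zero by the choice
of $V$. This proves (\ref{ann}).

Let $K\supset J$ be the largest subset such that $N\in\mathsf O^K$, and put
$E_K=\Ind_{P_J}^{P_K}E$. Admissibility and the tensor identity give
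$$\Theta^i(N)=R^i\Ind_{P_K}^G(E_K\otimes N).$$
The module $E_K$ has finitely many weights. It therefore has a finite filtration
in which each quotient is a direct sum of copies of a simple $P_K$-module $E_t$.
Put $H_t=R^i\Ind_{P_K}^G(E_t\otimes N)$. A product of the ideals $\Ann H_t$
kills $\Theta^i(N)$. Since $\Ann N$ is prime, (\ref{ann}) shows that it contains
one of them. Proposition 1 and Lemma 3 now give
$$2d_K\leq\GK\, U(\g)/\Ann N\leq2(n_K-i).$$
Hence $i\leq n_K-d_K\leq b_J$.
\end{proof}

\section{Proof of the upper bound}

Fix $J\subset S$, and write $P=P_J$ and $X=X_J$. We first transfer Proposition 2
to large characteristic. The weights of the modules will be bounded, but their
dimensions will not.

\begin{lem}
Let $\Lambda$ be a finite set of weights. For all sufficiently large $p$, the
following holds in characteristic $p$. If $E$ and $E'$ are finite-dimensional
$P$-modules with weights in $\Lambda$, and $E$ is admissible, then
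$$H^i(P,E\otimes\Delta(E'))=0\qquad\text{for } b_J<i\leq n_J .$$
\end{lem}

\begin{proof}
The functor $\Delta$ is exact, so we may take $E'$ simple. For large $p$ it is
then a Weyl module of $L_J$, and there are finitely many choices. Suppose that
the lemma fails. Then we can fix $i$ and a Weyl module $E'$ over $\Z$ such that,
for infinitely many $p$, there is a counterexample $E_p$ over a field
$\Bbbk_p$ of characteristic $p$.

Take ultraproducts along a nonprincipal ultrafilter on this set of primes. We
obtain an algebraically closed field $\Bbbk$ of characteristic zero and a
$\Bbbk$-vector space $E$. It is graded by $\Lambda$ and carries a compatible
action of the distribution algebra $\operatorname{Dist}(P_\Z)$. Since $\Lambda$
is finite, $E$ is a rational $P$-module.

Let $N$ be a $B_\Z$-module whose weights lie below finitely many weights, and
whose weight spaces are free of finite rank. The cohomology
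$H^*(B,E_p\otimes N)$ is computed by the part of weight zero in the Hochschild
complex $E_p\otimes N\otimes\Z[U]^{\otimes\bullet}$. Each term of this part is a
finite direct sum of weight spaces of $E_p$. Each differential is a matrix with
entries in $\operatorname{Dist}(U_\Z)$. The list of summands and these matrices
do not depend on $p$ or on $E_p$. Ultraproducts are exact, so $H^*(B,E\otimes N)$
is the ultraproduct of the groups $H^*(B,E_p\otimes N)$. The same argument
applies to $B\cap L_K$.

Restriction from $P$ to $B$ preserves cohomology. Taking $N=\Delta(E')$, we find
that $H^i(P,E\otimes\Delta(E'))\neq0$.

It remains to show that $E$ is admissible. Let $K\supset J$, and let $V$ be a
fixed Weyl module of $L_K$. Since $E_p$ is admissible,
$$H^j(B\cap L_K,E_p\otimes V)=H^j\big(L_K,(\Ind_P^{P_K}E_p)\otimes V\big).$$
The weights on the right are bounded independently of $p$. For large $p$, all
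the composition factors are therefore induced modules, and the group vanishes
for $j>0$. Thus $H^j(B\cap L_K,E\otimes V)=0$ for all $j>0$ and all $V$. In
characteristic zero this means that $R^j\Ind_P^{P_K}E=0$. So $E$ is admissible,
contrary to Proposition 2.
\end{proof}

Next we replace $F^e_*\cO$ by an equivariant bundle with bounded weights. Let
$St_e$ be the Steinberg module. Let $V_e$ be the sum of the simple $G$-modules
with $q$-restricted highest weight, and put
$$\mathsf P_e=St_e\otimes St_e^*\otimes V_e .$$
Over $G_e$, this module is projective and maps onto every simple module. Hence
$\Hom_{G_e}(\mathsf P_e,-)$ is exact and faithful. The group $G_e$ acts
$\cO$-linearly on $F^e_*\cO$. Using $G/G_e\simeq G$, we can therefore write
$$\Hom_{G_e}(\mathsf P_e,F^e_*\cO)=\cL(E_e)$$
for a finite-dimensional $P$-module $E_e$.

\begin{lem}
The module $E_e$ is admissible. Its weights lie in a finite set which depends
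neither on $p$ nor on $e$.
\end{lem}

\begin{proof}
Since $\mathsf P_e$ is projective over $G_e$, the $\cO$-module $\cL(E_e)$ is a
direct summand of a sum of copies of $F^e_*\cO$. For $\pi:X\to X_K$ and $j>0$,
we have $R^j\pi_*F^e_*\cO=F^e_*R^j\pi_*\cO=0$. This proves admissibility.

The fibre of $F^e_*\cO$ at the base point is the ring of functions on $G_eP/P$.
Its weights are the sums $\sum_{\beta\in\Sigma_J}r_\beta\beta$ with
$0\leq r_\beta<q$. The weights of $\mathsf P_e$ lie in $3q$ times the convex
hull of $W\rho$. A weight of $E_e$ is a difference of two such weights divided
by $q$, so it lies in a fixed bounded region.
\end{proof}

Put $V=H^0(X,A)$. The section $\cO\to A\otimes V^*$ vanishes nowhere. For
$1\leq i\leq n_J$, its Koszul complex gives an exact sequence of equivariant
vector bundles
\begin{equation}\label{koszul}
0\to\cO\to A\otimes V^*\to A^2\otimes\Lambda^2V^*\to\cdots\to
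A^i\otimes\Lambda^iV^*\to\cQ_i\to0 .
\end{equation}
Write $\cQ_i=\cL(Q_i)$. The weights of $Q_i$ do not depend on $p$. Let
$\eta_i\in H^i(P,Q_i^*)$ be the class of (\ref{koszul}). For a quasi-coherent
sheaf $\mathcal F$, we have the connecting map
$$\theta_i(\mathcal F):H^0(X,\cQ_i\otimes\mathcal F)\to H^i(X,\mathcal F).$$

\begin{lem}
Let $E$ be a finite-dimensional $P$-module and $E'=(E\otimes Q_i)^*$. If
$H^i(P,E\otimes\Delta(E'))=0$, then $\theta_i(\cL(E)\otimes M)=0$ for every
$\cD$-module $M$.
\end{lem}

\begin{proof}
A section of $\cQ_i\otimes\cL(E)\otimes M$ is an $\cO$-linear map
$\sigma:\cL(E')\to M$. Its image under $\theta_i$ is the image of
$\mathrm{Id}_E\otimes\eta_i$ under
$$H^i(P,E\otimes E')\longrightarrow H^i(X,\cL(E)\otimes\cL(E'))
\stackrel{\sigma}{\longrightarrow}H^i(X,\cL(E)\otimes M).$$
Let $M^\flat$ be the space of sections of the pullback of $M$ to $G$. Right
translations and the connection make it a $(\g,P)$-module. For every rational
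$P$-module $N$, we have $\Hom_\cO(\cL(N),M)=\Hom_P(N,M^\flat)$. A $P$-linear map
$E'\to M^\flat$ extends to $\Delta(E')$, so $\sigma$ extends to
$\cL(\Delta(E'))$. The displayed composite thus factors through
$H^i(P,E\otimes\Delta(E'))=0$.
\end{proof}

We can now prove Theorem 3. By Lemma 5, one finite set $\Lambda$ contains the
weights of all the modules $E_e$ and $(E_e\otimes Q_i)^*$, in all
characteristics. Choose $p_0$ so that Lemma 4 applies to this set, and do so for
every $J$. Let $p\geq p_0$ and $b_J<i\leq n_J$, and let $M$ be a $\cD$-module on
$X$.

Lemmas 4 and 6 give $\theta_i(\cL(E_e)\otimes M_e)=0$ for every $e$. This map is
obtained by applying $\Hom_{G_e}(\mathsf P_e,-)$ to the $G_e$-linear map
$\theta_i(F^e_*\cO\otimes M_e)$. The functor is faithful, so the latter map is
zero. By the projection formula, it is the connecting map
\begin{equation}\label{zero}
H^0(X,F^{e*}\cQ_i\otimes M)\longrightarrow H^i(X,M)
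\end{equation}
of the pullback of (\ref{koszul}) by $F^e$.

On the other hand, let $\xi\in H^i(X,M)$. It comes from $H^i(X,\mathcal G)$ for
some coherent $\cO$-submodule $\mathcal G$ of $M$. When $e$ is large, Serre's
theorem shows that $A^{qj}\otimes\mathcal G$ has no higher cohomology for
$1\leq j\leq i$. The connecting map
$H^0(X,F^{e*}\cQ_i\otimes\mathcal G)\to H^i(X,\mathcal G)$ is then surjective.
So $\xi$ lies in the image of (\ref{zero}), and $\xi=0$. \qed

\section{Proof of Theorem 1}

Let $G=SL_n$ and $X_K=\Fl(m)$. The group $W_{\overline K}$ is a Young subgroup of
type $\mu$. The Robinson--Schensted shape of $w_{\overline K}$ has columns of
lengths $\mu_i$, so that of $w_0w_{\overline K}$ has columns of lengths $\nu_j$.
The $a$-value of a permutation is the sum of $\binom r2$ over the column lengths
$r$ of its shape (see \cite{BX}). Hence
$$d_K=\binom n2-\sum_j\binom{\nu_j}2=\dim\Fl(\nu),\qquad n_K-d_K=c(m).$$
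Enlarging $K$ amounts to merging adjacent parts of $m$. Theorem 3 therefore gives
the upper bound in Theorem 1.

For the lower bound, choose $K'$ with $X_{K'}=\Fl(\nu)$. By Young's rule, the
Specht module $S^\mu$ occurs once in $\Ind_{W_{\overline K}}^W1$. If $I$ strictly
contains $\overline K$, the type of $W_I$ strictly dominates $\mu$, so $S^\mu$
does not occur in $\Ind_{W_I}^W1$. By (\ref{solomon}), it occurs in $R_K$. Now
$W_{K'}$ is the column group of a tableau of shape $\mu$, so
$\varepsilon_{K'}S^\mu\neq0$. Theorem 2 gives $\delta(\Fl(m))\geq c(m)$. Applying
this to every $m'\preceq m$ and using (\ref{mono}) completes the proof. \qed

\medskip

To obtain Corollary 1, we maximize $c(m)$ over all compositions of $n$. If $m$
has $k$ parts, then $\nu_1=n-k+1$.

Suppose that $2k-2\leq n$. We have $\dim\Fl(m)\leq t(n,k)$ and
$\dim\Fl(\nu)\geq(k-1)(n-k+1)$. A composition whose $k$ parts differ by at most
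one has at most two parts equal to $1$. If we place these at the ends, no two
edges of the graph meet. Then $\nu=(n-k+1,k-1)$, and both inequalities are
equalities.

Suppose that $2k-2>n$, and put $r=\nu_1\leq(n-1)/2$. We have
$\sum\binom{\nu_j}2\leq n(r-1)/2$ and $\sum\binom{m_i}2\geq n-k=r-1$. Hence
$$c(m)\leq\frac{(n-2)(r-1)}2\leq\frac{(n-2)(n-3)}4
\leq\Big\lfloor\frac{(n-2)^2}4\Big\rfloor .$$
The last number is the value already obtained for $k=2$. This proves the exact
formula.

Finally, $\binom n2-t(n,k)=n^2/(2k)+O(n)$, uniformly in $k$. So
$\binom n2-\delta(\Fl_n)$ differs by $O(n)$ from the minimum of
$n^2/(2k)+(k-1)(n-k+1)$ over $k\leq n/2+1$. The second term is at least
$(k-1)n/2$, so the minimum is reached for $k=O(\sqrt n)$. In that range the sum
is $n^2/(2k)+kn+O(n)$, whose minimum is $\sqrt2\,n^{3/2}+O(n)$. \qed

\section{Another family for which the two bounds agree}

Let $G$ be of type $B_r$ or $C_r$, and let $P_K$ be a maximal parabolic
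subgroup. Take $K'$ so that $X_{K'}$ is the quadric or the projective space of
dimension $2r-1$.

By (\ref{solomon}), $R_K$ is $\Ind_{W_K}^W\operatorname{sgn}$ with one copy of
$\operatorname{sgn}$ removed. It contains the reflection representation tensored
with $\operatorname{sgn}$. This constituent is not killed by $\varepsilon_{K'}$,
since $W_{K'}$ fixes a fundamental weight. It is also the special representation
of the two-sided cell of $w_0w_{\overline K}$. Its $a$-value is thus the lowest
degree in which it occurs in the coinvariant algebra. That degree is $\ell(w_0)$
minus the largest exponent $2r-1$, so $d_K=2r-1=n_{K'}$. Theorems 2 and 3 give
the following result.

\begin{cor}
Let $X$ be an isotropic Grassmannian of type $B_r$ or $C_r$. Then
$\delta(X)\geq\dim X-2r+1$ for every $p$, with equality for $p\geq p_0$.
\end{cor}

For a general flag variety outside type $A$, the two bounds need not agree, and
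the exact value of $\delta$ is not determined here.

\end{document}
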